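\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[top=27mm, bottom=27mm, left=22mm, right=22mm]{geometry}
\usepackage{xcolor}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{A power-saving upper bound for the tripod packing problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F(n)$ be the largest size of a subset of $\{1,\ldots,n\}^3$ in which, of any two triples, one is strictly smaller than the other in at least two coordinates. Determining $F(n)$ is Stein's tripod packing problem, an ordered form of the $(6,3)$-problem of Brown, Erd\H{o}s, and S\'os. The theorem of Ruzsa and Szemer\'edi gives $F(n)=o(n^2)$, but leaves open whether the answer is $n^{2-o(1)}$, as it is without the order. We prove that $F(n)\le n^{1.98}$ for every $n$. The proof is elementary and uses no removal lemma. It also yields a power saving for $s$-comparable sets of $r$-tuples whenever $2\le s<r$, and strengthens the theorem of Gowers and Long on Loh's problem. In addition, we show that the known near-quadratic constructions for the $(e+3,e)$-problem cannot succeed for any $e\ge22$.
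\end{abstract}

\section{Introduction}

Two triples of integers are \emph{$2$-comparable} if one of them is strictly smaller than the other in at least two coordinates. A set of triples is $2$-comparable if every two of its members are. Let $F(n)$ denote the maximum size of a $2$-comparable subset of $[n]^3$, where $[n]=\{1,\ldots,n\}$. Determining $F(n)$ is the \emph{tripod packing problem}, also known as the problem of monotonic matrices. It goes back to work of Hamaker and Stein on packing space by semicrosses \cite{HamakerStein1984}; see \cite{SteinSzabo1994,Stein1995,Tiskin2007}. It also arises as a Tur\'an problem for triangles on points in convex position \cite{AronovEtAl2019}.

Triples that differ in all three coordinates are always $2$-comparable. Hence a set of triples is $2$-comparable if and only if it has the following property:
\begin{equation}\label{eq:monotone}
\parbox{0.8\textwidth}{if two distinct triples agree in one coordinate, then one of them is strictly smaller than the other in both remaining coordinates.}
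\end{equation}
In other words, it is a linear tripartite $3$-uniform hypergraph in which the link of every vertex is an increasing matching. In particular, $F(n)\le n^2$.

This places the problem in the family studied by Brown, Erd\H{o}s, and S\'os \cite{BrownErdosSos1973}. Write $f_3(n,v,e)$ for the largest number of edges in a $3$-uniform hypergraph on $n$ vertices in which any $e$ edges span more than $v$ vertices. Property \eqref{eq:monotone} rules out three distinct edges of the form $(x,y,z')$, $(x,y',z)$, $(x',y,z)$, and so $F(n)\le f_3(3n,6,3)$. Ruzsa and Szemer\'edi \cite{RuzsaSzemeredi1978} proved that $f_3(n,6,3)=o(n^2)$. Using Behrend's sets \cite{Behrend1946}, they also showed that no power of $n$ can be saved. Erd\H{o}s, Frankl, and R\"odl \cite{ErdosFranklRodl1986} asked whether $f_3(n,e+3,e)\ge n^{2-o(1)}$ for all $e\ge3$. Kong, Shangguan, and Wang \cite{KongShangguanWang2026} recently constructed a single hypergraph with $n^{2-o(1)}$ edges that confirms this for all $e\le11$. Thus near-quadratic constructions survive many additional local restrictions, and one may ask whether they also survive the restriction \eqref{eq:monotone}.

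Tiskin \cite{Tiskin2007} used the $(6,3)$-theorem to prove that $F(n)=o(n^2)$. With Fox's bound for the removal lemma \cite{Fox2011}, this argument gives $F(n)\le n^2/\exp(\Omega(\log^*n))$. The best lower bound, due to Gowers and Long \cite{GowersLong2021}, is $F(n)=\Omega(n^{1.546})$. To our knowledge, no bound of the form $F(n)\le n^{2-\varepsilon}$ has been proved before.

The closest earlier result concerns a more restrictive condition. A sequence of triples is \emph{$2$-increasing} if each term is strictly smaller than every later term in at least two coordinates. Loh \cite{Loh2015} asked for the maximum length of such a sequence in $[n]^3$. Gowers and Long \cite{GowersLong2021} proved the bound $n^{2-\varepsilon}$, with $\varepsilon$ about $1/77$. Their proof uses the linear order of the sequence, which a $2$-comparable set need not have, and they left the $2$-comparable problem open.

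\subsection{Main results}

We show that the ordered problem has exponent strictly less than two.

\begin{theorem}\label{thm:main}
Let $X_1,X_2,X_3$ be finite linearly ordered sets. Every $2$-comparable set $T\subseteq X_1\times X_2\times X_3$ satisfies
\begin{equation*}
|T|\le\bigl(|X_1|\,|X_2|\,|X_3|\bigr)^{0.66}.
\end{equation*}
In particular, $F(n)\le n^{1.98}$ for every $n\ge1$.
\end{theorem}

Gowers and Long also considered longer tuples. A subset of $[n]^r$ is \emph{$s$-comparable} if, of any two of its members, one is strictly smaller than the other in at least $s$ coordinates. The pigeonhole principle bounds the size of such a set by $n^{r-s+1}$, and this is attained when $s=1$ or $s=r$. We obtain a power saving in every other case.

\begin{corollary}\label{cor:tuples}
For all integers $2\le s<r$, every $s$-comparable subset of $[n]^r$ has at most $n^{r-s+0.98}$ elements.
\end{corollary}

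The terms of a $2$-increasing sequence form a $2$-comparable set. Theorem~\ref{thm:main} therefore applies to Loh's problem and to the Ramsey question from which it arose.

\begin{corollary}\label{cor:loh}
Every $2$-increasing sequence in $[n]^3$ has length at most $n^{1.98}$. Consequently, every $3$-coloring of the edges of the transitive tournament on $N$ vertices contains a directed path on at least $N^{50/99}$ vertices that uses at most two colors.
\end{corollary}

We do not settle the question of Erd\H{o}s, Frankl, and R\"odl for any new value of $e$. We do show that the constructions of \cite{RuzsaSzemeredi1978,KongShangguanWang2026} cannot answer it in general. Like $2$-comparable sets, they decompose into small blocks, and this alone forces dense configurations.

\begin{theorem}\label{thm:blocks}
For every integer $e\ge22$ and every $\gamma>0$, there is an $\varepsilon>0$ such that the following holds for all sufficiently large $n$. Let $H$ be a linear tripartite $3$-uniform hypergraph with parts of size at most $n$ and with at least $n^{2-\varepsilon}$ edges. Suppose that each part is divided into blocks of size at most $q$, where $n^{\gamma}\le q\le n^{1/2-\gamma}$, and that the edges through any one vertex lie in at most $n^{1+\varepsilon}/q$ triples of blocks. Then some $e$ edges of $H$ span at most $e+3$ vertices.
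\end{theorem}

\begin{remark}\label{rem:blocks}
The block condition holds in two natural settings. If all links are monotone, as in the integer construction of Ruzsa and Szemer\'edi, we may take the blocks to be intervals. Alternatively, suppose that the parts are copies of $\mathbb F_p^d$ with $d\ge3$, and that all edges satisfy $z_j=x_j+y_j+g_j$, where $g_j$ is any function of the earlier coordinates of $x$ and $y$. This includes the construction in \cite{KongShangguanWang2026}. We may then form a block by fixing all but the last $\lfloor d/3\rfloor$ coordinates, since any two blocks of an edge determine the third.
\end{remark}

\subsection{Proof overview}

Gowers and Long \cite{GowersLong2021} bound a $2$-increasing sequence by a power of $|X_1||X_2||X_3|$, by dividing it into pieces and applying induction. We keep their choice of quantity, but replace the division by an optimization. We put weights on the vertices so as to maximize a weighted count of $T$. The maximizer defines a random element of $T$. The second-derivative test shows that its three coordinates are only weakly correlated (see Lemma~\ref{lem:extremal}). This step is the familiar linearization of a hypercontractive inequality, which goes back to Ahlswede and G\'acs \cite{AhlswedeGacs1976}; see \cite{BeigiGohari2018} for several variables.

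We then replace each coordinate by its rank, a uniform random variable in $[0,1]$. Fix one coordinate and resample the other two. By \eqref{eq:monotone}, these two ranks move in the same direction, up to a negligible error. Thus the sum of their absolute changes equals the absolute change of their sum. We estimate the expectations of these two quantities separately, and add over the three choices of the fixed coordinate.

The second quantity has total expectation at most $3/2$ for any three uniform random variables (see Lemma~\ref{lem:upper}). The first can be expanded in cosine modes; up to normalization, it is the complement of the correlation coefficient studied by Chatterjee \cite{Chatterjee2021}. Weak correlation bounds each mode, and these bounds alone recover exactly the trivial exponent $2$. The saving comes from the fact that they cannot all be attained. Attaining the bound for a mode forces two conditional expectations to be negatively correlated, and a positive kernel limits the total amount of negative correlation (see Lemma~\ref{lem:modes}). As a result, the first quantity has total expectation greater than $3/2$ (see Lemma~\ref{lem:lower}).

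Theorem~\ref{thm:main} is proved in Section~\ref{sec:triples}, and its two corollaries in Section~\ref{sec:tuples}. Appendix~\ref{app:blocks}, which is independent of the other sections, contains the proof of Theorem~\ref{thm:blocks}.

\section{The three-dimensional case}\label{sec:triples}

Throughout this section we put
\begin{equation*}
\theta=\frac{33}{50},\qquad \kappa=\frac1\theta-1=\frac{17}{33}.
\end{equation*}
Whenever the indices $i,j,\ell$ appear together, they satisfy $\{i,j,\ell\}=\{1,2,3\}$. A sum over $i$ of an expression symmetric in $j$ and $\ell$ has three terms.

\subsection{The extremal distribution and its basic properties}

Let $T\subseteq X_1\times X_2\times X_3$ be a nonempty $2$-comparable set. Define
\begin{equation}\label{eq:Lambda}
\Lambda=\Lambda(T)=\max_{w_1,w_2,w_3}\ \sum_{x\in T}\bigl(w_1(x_1)w_2(x_2)w_3(x_3)\bigr)^{\theta},
\end{equation}
where $w_i$ ranges over the probability distributions on $X_i$. The maximum exists by compactness. Uniform distributions show that
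\begin{equation}\label{eq:uniform}
|T|\le\Lambda\cdot\bigl(|X_1|\,|X_2|\,|X_3|\bigr)^{\theta}.
\end{equation}
Our aim is to bound $\Lambda$ by an absolute constant. Fix a maximizer $(w_1,w_2,w_3)$, and let $\xi=(\xi_1,\xi_2,\xi_3)$ be the random element of $T$ with
\begin{equation*}
\mathbb P(\xi=x)=\Lambda^{-1}\bigl(w_1(x_1)w_2(x_2)w_3(x_3)\bigr)^{\theta}\qquad(x\in T).
\end{equation*}

\begin{lemma}\label{lem:extremal}
For each $i$, the coordinate $\xi_i$ has distribution $w_i$, and $w_i(v)\le1/\Lambda$ for all $v\in X_i$. Moreover, all functions $f_i:X_i\to\mathbb R$ satisfy
\begin{equation}\label{eq:discrete-variance}
\Var\Bigl(\sum_{i=1}^3f_i(\xi_i)\Bigr)\le(1+\kappa)\sum_{i=1}^3\Var f_i(\xi_i).
\end{equation}
\end{lemma}

\begin{proof}
For real $t$, substitute in \eqref{eq:Lambda} the distributions proportional to $w_ie^{tf_i}$. Maximality gives
\begin{equation*}
\log\E\exp\Bigl(t\theta\sum_{i=1}^3f_i(\xi_i)\Bigr)\le\theta\sum_{i=1}^3\log\sum_{v\in X_i}w_i(v)e^{tf_i(v)}.
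\end{equation*}
Both sides are smooth in $t$ and vanish at $t=0$, so their first derivatives agree there. Since the $f_i$ are arbitrary, $\xi_i$ has distribution $w_i$. Comparing second derivatives at $t=0$ now gives
\begin{equation*}
\theta^2\Var\Bigl(\sum_{i=1}^3f_i(\xi_i)\Bigr)\le\theta\sum_{i=1}^3\Var f_i(\xi_i),
\end{equation*}
which is \eqref{eq:discrete-variance}.

Finally, fix $v\in X_i$. By \eqref{eq:monotone}, the triples $x\in T$ with $x_i=v$ have distinct values of $x_j$ and distinct values of $x_\ell$. Since $\theta\ge1/2$, the Cauchy--Schwarz inequality yields
\begin{equation*}
\Lambda w_i(v)=\Lambda\,\mathbb P(\xi_i=v)\le\sum_{x\in T:\,x_i=v}\sqrt{w_j(x_j)w_\ell(x_\ell)}\le1.\qedhere
\end{equation*}
\end{proof}

We next pass to ranks. Call a random vector $U=(U_1,U_2,U_3)$ \emph{weakly correlated} if each $U_i$ is uniform on $[0,1]$ and
\begin{equation}\label{eq:variance}
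\Var\Bigl(\sum_{i=1}^3f_i(U_i)\Bigr)\le(1+\kappa)\sum_{i=1}^3\Var f_i(U_i)
\end{equation}
for all bounded measurable functions $f_1,f_2,f_3$. For any random vector $U$ in $[0,1]^3$, let $U^{(i)}$ be a conditionally independent copy of $U$ given $U_i$, and write
\begin{equation*}
\Delta_{ij}=U_j-U^{(i)}_j\qquad(j\ne i).
\end{equation*}

\begin{lemma}\label{lem:ranks}
There is a weakly correlated random vector $U$ such that, almost surely,
\begin{equation}\label{eq:aligned}
|\Delta_{ij}|+|\Delta_{i\ell}|\le|\Delta_{ij}+\Delta_{i\ell}|+\frac2\Lambda\qquad(1\le i\le3).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta_1,\zeta_2,\zeta_3$ be uniform on $[0,1]$, independent of each other and of $\xi$. Put
\begin{equation*}
U_i=\sum_{v<\xi_i}w_i(v)+\zeta_iw_i(\xi_i).
\end{equation*}
By Lemma~\ref{lem:extremal}, $U_i$ is uniform on $[0,1]$. It determines $\xi_i$ and $\zeta_i$ almost surely.

To verify \eqref{eq:variance}, write $f_i(U_i)=\bar f_i(\xi_i)+\rho_i$, where $\bar f_i(\xi_i)=\E[f_i(U_i)\mid\xi_i]$. Given $\xi$, the variables $\rho_i$ are independent and have mean zero. Hence
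\begin{equation*}
\Var\Bigl(\sum_if_i(U_i)\Bigr)=\Var\Bigl(\sum_i\bar f_i(\xi_i)\Bigr)+\sum_i\E\rho_i^2,
\qquad
\Var f_i(U_i)=\Var\bar f_i(\xi_i)+\E\rho_i^2.
\end{equation*}
Thus \eqref{eq:variance} follows from \eqref{eq:discrete-variance}.

The vectors $U$ and $U^{(i)}$ come from two triples of $T$ that agree in coordinate $i$. If these triples are distinct, then $\Delta_{ij}\Delta_{i\ell}\ge0$ by \eqref{eq:monotone}, and so $|\Delta_{ij}|+|\Delta_{i\ell}|=|\Delta_{ij}+\Delta_{i\ell}|$. If they coincide, then $|\Delta_{ij}|$ and $|\Delta_{i\ell}|$ are at most $1/\Lambda$ by Lemma~\ref{lem:extremal}. In both cases \eqref{eq:aligned} holds.
\end{proof}

\subsection{Comparing two mean differences}

We first bound the right-hand side of \eqref{eq:aligned}. This uses the following classical inequality for the mean difference \cite{Glasser1962}, whose short proof we recall.

\begin{lemma}\label{lem:gini}
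If $W$ and $W'$ are independent copies of a bounded real random variable, then $\E|W-W'|\le2\sqrt{\Var W/3}$.
\end{lemma}

\begin{proof}
Let $W''$ be a third independent copy, and put $\sigma(w)=\E\sgn(w-W')$. By symmetry,
\begin{equation*}
\E|W-W'|=2\,\E\bigl[(W-\E W)\sigma(W)\bigr],\qquad
\E\sigma(W)^2=\E\bigl[\sgn(W-W')\sgn(W-W'')\bigr].
\end{equation*}
For any three real numbers, the sum of the last product over the three choices of the number playing the role of $W$ is at most one. Therefore $\E\sigma(W)^2\le1/3$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:upper}
If $U_1,U_2,U_3$ are each uniform on $[0,1]$, then
\begin{equation*}
\sum_{i=1}^3\E|\Delta_{ij}+\Delta_{i\ell}|\le\frac32.
\end{equation*}
\end{lemma}

\begin{proof}
Put $W_i=U_j+U_\ell-U_i/2$. Then $\Delta_{ij}+\Delta_{i\ell}$ is the difference of two conditionally independent copies of $W_i$ given $U_i$. Applying Lemma~\ref{lem:gini} conditionally, and then Jensen's inequality, we get
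\begin{equation*}
\E|\Delta_{ij}+\Delta_{i\ell}|\le2\,\E\sqrt{\Var(W_i\mid U_i)/3}\le2\sqrt{\Var W_i/3}.
\end{equation*}
In the sum of the three variances, each covariance of two distinct coordinates has coefficient $2(1-\frac12-\frac12)=0$. Consequently,
\begin{equation*}
\sum_{i=1}^3\Var W_i=\frac94\sum_{i=1}^3\Var U_i=\frac9{16}.
\end{equation*}
By the Cauchy--Schwarz inequality, the sum in the lemma is at most $2\sqrt{9/16}=3/2$.
\end{proof}

We now turn to the left-hand side of \eqref{eq:aligned}. For $k\ge1$, let $c_k(u)=\sqrt2\cos(\pi ku)$. Each $c_k$ has mean zero and variance one on $[0,1]$. Given a weakly correlated vector $U$, define
\begin{equation}\label{eq:modes}
g_k=\E[c_k(U_1)\mid U_2],\qquad h_k=\E[c_k(U_1)\mid U_3],\qquad
a_k=\E g_k^2+\E h_k^2,\qquad b_k=\E[g_kh_k].
\end{equation}

\begin{lemma}\label{lem:modes}
For every $k\ge1$, we have
\begin{equation}\label{eq:one-mode}
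0\le a_k\le\kappa,\qquad 2b_k\le\kappa a_k-\frac{a_k^2}{\kappa}.
\end{equation}
Furthermore, for every $\tau>0$,
\begin{equation}\label{eq:all-modes}
\sum_{k\ge1}\frac{b_k}{k^2+\tau^2}\ge-\frac1{\tau^2}.
\end{equation}
\end{lemma}

\begin{proof}
The variables $c_k(U_1)$, $g_k$, and $h_k$ are bounded and have mean zero, and $\E[c_k(U_1)(g_k+h_k)]=a_k$. Applying \eqref{eq:variance} to $\alpha c_k(U_1)$, $g_k$, and $h_k$, where $\alpha$ is real, gives
\begin{equation*}
\alpha^2+2\alpha a_k+a_k+2b_k\le(1+\kappa)(\alpha^2+a_k).
\end{equation*}
The choice $\alpha=a_k/\kappa$ yields the bound on $b_k$ in \eqref{eq:one-mode}. Combining it with the Cauchy--Schwarz inequality, we obtain
\begin{equation*}
a_k^2\le\E(g_k+h_k)^2=a_k+2b_k\le(1+\kappa)a_k-\frac{a_k^2}{\kappa}.
\end{equation*}
This rearranges to $a_k^2\le\kappa a_k$, and hence $a_k\le\kappa$.

For \eqref{eq:all-modes}, we use the standard Fourier series
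\begin{equation}\label{eq:series}
\Phi(t)=\sum_{k\in\mathbb Z}\frac{\cos(\pi kt)}{k^2+\tau^2}
=\frac{\pi\cosh\bigl(\pi\tau(1-|t|)\bigr)}{\tau\sinh(\pi\tau)}\qquad(|t|\le2).
\end{equation}
Since $\Phi$ is positive, all $u,v\in[0,1]$ satisfy
\begin{equation*}
\frac1{\tau^2}+\sum_{k\ge1}\frac{c_k(u)c_k(v)}{k^2+\tau^2}=\frac{\Phi(u-v)+\Phi(u+v)}2>0.
\end{equation*}
Integrate in $u$ against the conditional law of $U_1$ given $U_2$, and in $v$ against the conditional law of $U_1$ given $U_3$. The series converges uniformly, and $c_k(u)c_k(v)$ integrates to $g_kh_k$. Taking expectations gives \eqref{eq:all-modes}.
\end{proof}

The next lemma combines these constraints. The relevant threshold is $\pi^2/12=0.82246\ldots$.

\begin{lemma}\label{lem:sum}
The numbers in \eqref{eq:modes} satisfy $\sum_{k\ge1}a_k/k^2<0.8223$.
\end{lemma}

\begin{proof}
Put $\omega_k=8/(k^2+324)$. Inequality \eqref{eq:all-modes} with $\tau=18$ states that $\sum_k\omega_kb_k\ge-2/81$. Together with \eqref{eq:one-mode}, this gives
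\begin{equation}\label{eq:lagrange}
\sum_{k\ge1}\frac{a_k}{k^2}\le\frac2{81}+\sum_{k\ge1}Q_k(a_k),
\qquad\text{where}\quad
Q_k(a)=\frac a{k^2}+\frac{\omega_k}2\Bigl(\kappa a-\frac{a^2}\kappa\Bigr).
\end{equation}
Each $Q_k$ is a concave quadratic. For $k\le8$, we have
\begin{equation*}
k^2Q_k'(\kappa)=1-k^2\omega_k\Bigl(1-\frac\kappa2\Bigr)\ge1-\frac{512}{388}\cdot\frac{49}{66}>0.
\end{equation*}
Thus $Q_k$ is increasing on $[0,\kappa]$, and
\begin{equation*}
Q_k(a_k)\le Q_k(\kappa)=\frac\kappa{k^2}-\frac{4\kappa(1-\kappa)}{k^2+324}\qquad(k\le8).
\end{equation*}
For the remaining indices, we use the maximum of $Q_k$ over the real line:
\begin{equation*}
Q_k(a_k)\le\frac{\kappa}{2\omega_k}\Bigl(\frac1{k^2}+\frac{\kappa\omega_k}2\Bigr)^2
=\Bigl(\frac\kappa{16}+\frac{\kappa^2}2\Bigr)\frac1{k^2}+\frac{81\kappa}{4k^4}+\frac{\kappa^3}{k^2+324}\qquad(k\ge9).
\end{equation*}
The five sums that occur satisfy
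\begin{gather*}
\sum_{k\le8}\frac1{k^2}<1.527423,\qquad \sum_{k\le8}\frac1{k^2+324}>0.022971,\\
\sum_{k\ge9}\frac1{k^2}<0.117513,\qquad \sum_{k\ge9}\frac1{k^4}<0.000540,\qquad \sum_{k\ge9}\frac1{k^2+324}<0.062753.
\end{gather*}
The three tails are found by subtracting the first eight terms from the full sums. These are $\pi^2/6$, $\pi^4/90$, and $\frac{\pi}{36}\coth(18\pi)-\frac1{648}$, the last by \eqref{eq:series} at $t=0$. Substituting $\kappa=17/33$ into \eqref{eq:lagrange} and listing the terms in the order above, we conclude that
\begin{equation*}
\sum_{k\ge1}\frac{a_k}{k^2}<0.02470+0.78686-0.02294+0.01938+0.00564+0.00858=0.82222.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:lower}
Every weakly correlated vector $U$ satisfies
\begin{equation*}
\sum_{i=1}^3\E\bigl(|\Delta_{ij}|+|\Delta_{i\ell}|\bigr)>1.5001.
\end{equation*}
\end{lemma}

\begin{proof}
Let $u,v\in[0,1]$. Apply Parseval's identity to the indicator of the interval between $u$ and $v$, in the orthonormal basis $\{\sqrt2\sin(\pi kt):k\ge1\}$ of $L^2[0,1]$. This gives
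\begin{equation*}
|u-v|=\sum_{k\ge1}\frac{(c_k(u)-c_k(v))^2}{\pi^2k^2}.
\end{equation*}
By conditional independence, $\E\bigl(c_k(U_1)-c_k(U_1^{(2)})\bigr)^2=2-2\,\E g_k^2$. The same identity holds for $U^{(3)}$, with $h_k$ in place of $g_k$. Therefore, by Lemma~\ref{lem:sum},
\begin{equation*}
\E|\Delta_{21}|+\E|\Delta_{31}|=\sum_{k\ge1}\frac{4-2a_k}{\pi^2k^2}>\frac23-\frac{2\cdot0.8223}{\pi^2}.
\end{equation*}
Weak correlation is symmetric in the three coordinates, so the same bound holds with coordinate $2$ or $3$ in the role of coordinate $1$. The three bounds account for all six terms in the lemma. Their sum is $2-6\cdot0.8223/\pi^2>1.5001$.
\end{proof}

\noindent\emph{Remark.}
Inequality \eqref{eq:all-modes} is the source of the power saving. The bounds $a_k\le\kappa$ alone would give the lower bound $2-\kappa$ in Lemma~\ref{lem:lower}. This exceeds $3/2$ exactly when $\theta>2/3$, which corresponds to the trivial estimate $F(n)\le n^2$. However, when $\kappa$ is near $1/2$, a mode with $a_k=\kappa$ has $b_k$ near $-1/8$, and \eqref{eq:all-modes} prevents this from happening for all $k$.

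\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $T$ is nonempty. Let $U$ be the vector given by Lemma~\ref{lem:ranks}. Take expectations in \eqref{eq:aligned} and sum over $i$. Lemmas~\ref{lem:upper} and~\ref{lem:lower} give $1.5001<1.5+6/\Lambda$, and so $\Lambda<60000$. By \eqref{eq:uniform}, every $2$-comparable set satisfies
\begin{equation}\label{eq:with-constant}
|T|\le60000\,\bigl(|X_1|\,|X_2|\,|X_3|\bigr)^{\theta}.
\end{equation}

We remove the constant with the usual product construction (see \cite{GowersLong2021}). For $m\ge1$, regard $T^m$ as a subset of $X_1^m\times X_2^m\times X_3^m$, with each $X_i^m$ ordered lexicographically. Given two distinct members of $T^m$, consider the first position at which they contain different triples of $T$. One of these triples is smaller in at least two coordinates, and the corresponding member of $T^m$ is lexicographically smaller in the same coordinates. Hence $T^m$ is $2$-comparable. Apply \eqref{eq:with-constant} to $T^m$, take $m$th roots, and let $m\to\infty$. This gives $|T|\le(|X_1||X_2||X_3|)^{\theta}$. Since $3\theta=1.98$, the bound on $F(n)$ follows.
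\end{proof}

\section{Longer tuples and colored tournaments}\label{sec:tuples}

Both corollaries reduce to the three-dimensional case.

\begin{proof}[Proof of Corollary~\ref{cor:tuples}]
Divide an $s$-comparable subset of $[n]^r$ into at most $n^{r-s-1}$ classes according to the last $r-s-1$ coordinates. Of any two tuples in the same class, one is strictly smaller than the other in at least $s$ of the first $s+1$ coordinates. Since $s\ge2$, it is strictly smaller in at least two of the first three. Projection onto these three coordinates is therefore injective on each class, and its image is $2$-comparable. By Theorem~\ref{thm:main}, each class has at most $n^{1.98}$ elements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loh}]
The first assertion is immediate from Theorem~\ref{thm:main}. For the second we use Loh's labeling \cite{Loh2015}. Let $n$ be the largest number of vertices in a directed path using at most two colors. Assign to each vertex $v$ the triple whose $i$th coordinate is the largest number of vertices in a directed path that ends at $v$ and avoids color $i$. This triple lies in $[n]^3$. If the edge from $u$ to $v$ has color $i$, then the triple of $u$ is strictly smaller than that of $v$ in both coordinates other than $i$. The $N$ triples thus form a $2$-increasing sequence. Hence $N\le n^{99/50}$.
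\end{proof}

\appendix
\section{Dense configurations from small blocks}\label{app:blocks}

We count copies of $K_{2,3}$ inside triples of blocks, and find many copies that use the same six vertices of the first part.

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
Put $\varepsilon=\gamma/30$, and let $V_1,V_2,V_3$ be the parts of $H$. For each triple $B$ of blocks, let $G_B$ be the bipartite graph formed by the pairs $(y,z)$ for which some edge $(x,y,z)$ of $H$ lies in $B$. By linearity, these graphs are edge-disjoint, and each pair $(y,z)$ determines its vertex $x$, which we call its \emph{color}. By hypothesis, the graphs $G_B$ have at most $2n^{2+\varepsilon}/q$ non-isolated vertices in total, counted with multiplicity.

Let $D=qn^{-2\varepsilon}/4$. In each $G_B$, repeatedly delete vertices of degree less than $D$. This removes at most $n^{2-\varepsilon}/2$ edges altogether. Each $G_B$ has at most $q^2$ edges, so at least $n^{2-\varepsilon}/(2q^2)$ of the graphs remain nonempty. Each of these has at least $D^2$ edges.

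Consider maps of $K_{2,3}$ into such a graph that preserve edges and send the side of size two into $V_2$. By two applications of Jensen's inequality, there are at least $(D^2/q^2)^6q^5=4^{-12}n^{-24\varepsilon}q^5$ of them. At most $4q^4$ are not injective, which is negligible because $q\ge n^{30\varepsilon}$. Summing over $B$, we obtain $\Omega(n^{2-25\varepsilon}q^3)$ labeled copies of $K_{2,3}$.

The six colors of a copy lie in one block of $V_1$, so there are at most $nq^5$ possible sequences of colors. Some sequence is therefore shared by
\begin{equation*}
\Omega\bigl(n^{1-25\varepsilon}q^{-2}\bigr)=\Omega(n^{\gamma})
\end{equation*}
copies. Since $H$ is linear and $K_{2,3}$ is connected, a copy with these colors is determined by the image of any one of its five vertices. Each vertex of $V_2\cup V_3$ thus lies in at most three of these copies. For large $n$, we can greedily choose $\lceil e/6\rceil$ of them that are pairwise disjoint in $V_2\cup V_3$.

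Write $e=6k+j$ with $0\le j\le5$. Take all edges of $k$ of the chosen copies and, if $j>0$, take $j$ edges of one more. These $j$ edges can be chosen to cover at most $j+1$ vertices of $V_2\cup V_3$, and at most $j$ such vertices if $j\ge4$. The corresponding $e$ edges of $H$ use at most six vertices of $V_1$. If $k\ge4$, they span at most $6+5k+j+1\le e+3$ vertices. Otherwise, $e\ge22$ forces $k=3$ and $j\ge4$, and they span at most $6+15+j=e+3$ vertices.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AhlswedeGacs1976}
R.~Ahlswede and P.~G\'acs, Spreading of sets in product spaces and hypercontraction of the Markov operator, \emph{Ann. Probab.} 4 (1976), 925--939.

\bibitem{AronovEtAl2019}
B.~Aronov, V.~Dujmovi\'c, P.~Morin, A.~Ooms, and L.~F.~S.~X. da Silveira, More Tur\'an-type theorems for triangles in convex point sets, \emph{Electron. J. Combin.} 26 (2019), Paper 1.8.

\bibitem{Behrend1946}
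F.~A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. U.S.A.} 32 (1946), 331--332.

\bibitem{BeigiGohari2018}
S.~Beigi and A.~Gohari, $\Phi$-entropic measures of correlation, \emph{IEEE Trans. Inform. Theory} 64 (2018), 2193--2211.

\bibitem{BrownErdosSos1973}
W.~G. Brown, P.~Erd\H{o}s, and V.~T. S\'os, Some extremal problems on $r$-graphs, in \emph{New Directions in the Theory of Graphs}, Academic Press, 1973, 53--63.

\bibitem{Chatterjee2021}
S.~Chatterjee, A new coefficient of correlation, \emph{J. Amer. Statist. Assoc.} 116 (2021), 2009--2022.

\bibitem{ErdosFranklRodl1986}
P.~Erd\H{o}s, P.~Frankl, and V.~R\"odl, The asymptotic number of graphs not containing a fixed subgraph and a problem for hypergraphs having no exponent, \emph{Graphs Combin.} 2 (1986), 113--121.

\bibitem{Fox2011}
J.~Fox, A new proof of the graph removal lemma, \emph{Ann. of Math.} 174 (2011), 561--579.

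\bibitem{Glasser1962}
G.~J. Glasser, Variance formulas for the mean difference and coefficient of concentration, \emph{J. Amer. Statist. Assoc.} 57 (1962), 648--654.

\bibitem{GowersLong2021}
W.~T. Gowers and J.~Long, The length of an $s$-increasing sequence of $r$-tuples, \emph{Combin. Probab. Comput.} 30 (2021), 686--721.

\bibitem{HamakerStein1984}
W.~Hamaker and S.~Stein, Combinatorial packing of $\mathbb R^3$ by certain error spheres, \emph{IEEE Trans. Inform. Theory} 30 (1984), 364--368.

\bibitem{KongShangguanWang2026}
X.~Kong, C.~Shangguan, and X.~Wang, A near-quadratic lower bound for the Brown--Erd\H{o}s--S\'os $(9,6)$-problem, arXiv:2611.05261, 2026.

\bibitem{Loh2015}
P.-S. Loh, Directed paths: from Ramsey to Ruzsa and Szemer\'edi, arXiv:1505.07312, 2015.

\bibitem{RuzsaSzemeredi1978}
I.~Z. Ruzsa and E.~Szemer\'edi, Triple systems with no six points carrying three triangles, in \emph{Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18, North-Holland, 1978, 939--945.

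\bibitem{Stein1995}
S.~K. Stein, Packing tripods, \emph{Math. Intelligencer} 17 (1995), no.~2, 37--39.

\bibitem{SteinSzabo1994}
S.~K. Stein and S.~Szab\'o, \emph{Algebra and Tiling}, Carus Mathematical Monographs 25, Mathematical Association of America, 1994.

\bibitem{Tiskin2007}
A.~Tiskin, Packing tripods: narrowing the density gap, \emph{Discrete Math.} 307 (2007), 1973--1981.

\end{thebibliography}

\end{document}
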